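\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\by}{{\boldsymbol y}}
\newcommand{\bp}{{\boldsymbol p}}
\newcommand{\bb}{{\boldsymbol b}}
\newcommand{\bX}{{\boldsymbol X}}
\newcommand{\bY}{{\boldsymbol Y}}
\newcommand{\bB}{{\boldsymbol B}}
\newcommand{\bH}{{\boldsymbol H}}
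\newcommand{\bd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title[The optimal convergence exponent for smooth data]{Hamilton-Jacobi equations in the Wasserstein space: the optimal convergence exponent for smooth data is one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the $N$-particle Hamilton-Jacobi equations of mean field control converge to their limit when the data are smooth and the Hamiltonian is strictly convex in the momentum. No convexity in the measure is assumed, so the limit may have shocks. The best dimension-free global rate known in this regime was $N^{-1/2}$, without common noise. We prove (i) the rate $N^{-1+\eps}$ for every $\eps>0$, in every dimension and with a common noise of any intensity, and (ii) the rate $N^{-1}\log N$ when there is no common noise. Both are uniform over all times and configurations. In the second case we also show that the law of the optimal particle system is within relative entropy $O(\log N)$ of a mixture of product measures, with no uniqueness or stability hypothesis. Examples show that the logarithm is necessary, and that without strict convexity the error can be of order $N^{-1/2}$.
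\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given $a_0\ge0$, a Hamiltonian $H:\T^d\times\R^d\times\cP(\T^d)\to\R$ and a terminal cost $G:\cP(\T^d)\to\R$, consider on $[0,T]\times\cP(\T^d)$ the equation
\begin{equation}\label{hjb}\tag{HJB}
-\partial_tU-\cL U+\int_{\T^d}H\big(x,D_mU(t,m,x),m\big)\,m(dx)=0,\qquad U(T,\cdot)=G,
\end{equation}
where
\[
\cL U=(1+a_0)\int\tr D_xD_mU(t,m,x)\,m(dx)+a_0\iint\tr D_{mm}U(t,m,x,y)\,m(dx)m(dy).
\]
Its particle approximation, set on $[0,T]\times(\T^d)^N$, is
\begin{equation}\label{hjbn}\tag{$\mathrm{HJB}_N$}
-\partial_tV^N-\cL^NV^N+\frac1N\sum_{i=1}^NH\big(x^i,ND_{x^i}V^N,m^N_\bx\big)=0,\qquad V^N(T,\bx)=G(m^N_\bx),
\end{equation}
with $m^N_\bx=\frac1N\sum_i\delta_{x^i}$ and $\cL^N=\sum_i\Delta_{x^i}+a_0\sum_{i,j}\tr D_{x^ix^j}$. When $H$ is convex in $p$, these are the dynamic programming equations of a mean field control problem and of its $N$-particle version, and $a_0$ is the intensity of the common noise.

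Daudin, Jackson and Seeger \cite{DJS} proved that \eqref{hjb} has a unique viscosity solution and that $V^N(t,\bx)-U(t,m^N_\bx)\to0$ uniformly. We ask how large this difference is when the data are smooth. If $U$ is smooth, then $U(t,m^N_\bx)$ solves \eqref{hjbn} up to the term
\begin{equation}\label{self}
\frac1N\int\tr D_{mm}U(t,m^N_\bx,x,x)\,m^N_\bx(dx),
\end{equation}
and the answer is $O(1/N)$. However, smooth data do not make $U$ smooth, because optimal trajectories need not be unique \cite{BC}. At a shock \eqref{self} is infinite, and fluctuations of size $N^{-1/2}$ in the empirical measure might be expected to change the value by the same amount. We show that they do not.

\subsection{Some existing approaches to the rate}

\paragraph{\textit{Using the smoothness of $U$:}} The rate $1/N$ holds when \eqref{hjb} has a classical solution \cite{GPW}. For $a_0=0$, Cardaliaguet, Jackson, Mimikos-Stamatopoulos and Souganidis \cite{CJMS} obtained it locally, in an open dense set on which $U$ is smooth. Their constants are not uniform near the boundary of this set.

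\paragraph{\textit{Regularizing $U$:}} After the qualitative result of \cite{Lac} and the algebraic rate of \cite{CDJS}, Daudin, Delarue and Jackson \cite{DDJ} proved the global rate $N^{-1/2}$ for regular data and $a_0=0$. They replace $U$ by an approximate subsolution and bound \eqref{self} uniformly. The method was extended to common noise, with dimension-dependent rates, in \cite{CDJM}.

\paragraph{\textit{Lipschitz data:}} For costs which are only $\bd_1$-Lipschitz, the optimal rates were found by Munoz \cite{Mun}, also with additive common noise. They depend on the dimension, the exponent $4/7$ appearing when $d=1$.

\paragraph{\textit{Finite-dimensional and Gibbs analogues:}} The term \eqref{self} resembles a viscosity $\eps=1/N$. For uniformly convex Hamiltonians in finite dimensions, Chaintron and Daudin \cite{ChD} (see also Cirant and Goffi \cite{CG}) improved the classical vanishing viscosity rate $\sqrt\eps$ to $\eps\log(1/\eps)$. This is the closest precedent for our results, but its constants grow with the dimension, which here is infinite. When $a_0=0$ and $H=\frac12|p|^2-F(m)$, the Cole-Hopf transform turns $V^N$ into a free energy, and the question is related to nonlinear large deviations \cite{CD,Eld,Aus}. That transform is not available for other Hamiltonians or for $a_0>0$.

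\subsection{Our results}

Let $H$ and $G$ be smooth, with $D^2_{pp}H>0$. The dependence of $H$ on $m$ need not be separated from its dependence on $p$. Theorem \ref{thm.common} states that, for every $a_0\ge0$ and $\eps>0$,
\[
-C_\eps N^{-1+\eps}\le V^N(t,\bx)-U(t,m^N_\bx)\le CN^{-1}\qquad\text{for all }(t,\bx).
\]
If $a_0=0$, the left side improves to $-CN^{-1}\log N$ (Theorem \ref{thm.log}), and we obtain a global form of propagation of chaos (Theorem \ref{thm.chaos}). Theorem \ref{thm.sharp} shows that $N^{-1}\log N$ cannot be improved for any $a_0$. It also shows that strict convexity is essential: in the larger class of Hamiltonians treated in \cite{DJS}, smooth data can produce an error of order $N^{-1/2}$. Upper bounds of order $1/N$ are of a known kind (see \cite{DDJ}), and the lower bounds are the new part.

\subsection{Proof strategy}

For Theorem \ref{thm.common} we estimate \eqref{self} only in expectation, along the optimal $N$-particle flow. In place of $U$ we use the average $\int V^M\,dm^{\otimes M}$, as in \cite{CGKPR,DJS}, with $M$ a power of $N$. The derivative bounds of \cite{DJS} show that its second derivative in $m$ is a smooth kernel whose norms are polynomial in $N$. This kernel therefore has effective rank $N^\eps$, and we must bound its negative eigenvalues.

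Optimality gives such a bound in directions which are known in advance. If a unit vector $\xi$ is known at time $t-\tau$, the controller can move the system along $\xi$ at a cost of order $1/\tau$. Hence the expected Hessian of $NV^N$ at time $t$ is at least $-C/\tau$ in that direction. We prove this by differentiating the equation twice along the flow, in the spirit of the adjoint method \cite{Eva}, and transfer it to the test function by a Bismut-type formula \cite{Bis}. The common noise contributes only martingales to these computations.

The eigenvectors of the kernel are not known in advance. The main new step, Proposition \ref{prop.predict}, constructs a subspace of dimension $N^{O(\eps)}$, known at time $t-\tau$, which captures a fixed fraction of every relevant eigenvector at time $t$. It works for arbitrarily concentrated configurations. Its proof uses leverage scores, an idea from random least squares approximation \cite{CDL}.

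Without common noise we may condition on the future, and we argue differently. We fix finitely many statistics of the whole trajectory to precision $N^{-1/2}$, at a cost $O(N^{-1}\log N)$. We then make the particles independent. Strict convexity pays for the fluctuations of all remaining statistics. Decompositions into nearly product measures are familiar from \cite{Eld,Aus}, and the comparison with independent controls from \cite{JL}.

\subsection{Outlook}

When $a_0>0$ we determine the exponent but not the exact order: we do not know whether $N^\eps$ can be replaced by a power of $\log N$. The argument of Section \ref{sec.log} does not apply, since conditioning would anticipate the common noise. Both proofs use the non-degeneracy of the idiosyncratic noise.

\section{Preliminaries and main results}

\subsection{Basic notation}

We write $\bd_1$ for the 1-Wasserstein distance, $\frac{\delta}{\delta m}$ for the linear derivative, and $D_m=D_y\frac{\delta}{\delta m}$. The Euclidean norm $|\cdot|$ is never normalized by $N$. Relative entropy is denoted by $\cR(\cdot|\cdot)$. Constants $c,C>0$ depend only on $d,T,a_0,H,G$ and on the parameters of the statement being proved. They never depend on $N$.

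A function of $m$ and of finite-dimensional variables is \emph{smooth} if it has linear derivatives in $m$ of all orders, and all partial derivatives of these in the finite-dimensional variables, including the auxiliary ones, exist and are jointly continuous.

Fix $s=d+1$ and let $\|\cdot\|_{-s}$ be the norm of $H^{-s}(\T^d)$. The map $x\mapsto\delta_x$ is bounded and Lipschitz into $H^{-s}$. For smooth $\Psi$,
\begin{equation}\label{taylor}
|\Psi(m')-\Psi(m)|\le C\|m'-m\|_{-s},\qquad
\Big|\Psi(m')-\Psi(m)-\int\frac{\delta\Psi}{\delta m}(m,\cdot)\,d(m'-m)\Big|\le C\|m'-m\|_{-s}^2.
\end{equation}
If $\bY=(Y^1,\dots,Y^M)$ is an i.i.d.\ sample from $m$, then by \cite{FG}
\begin{equation}\label{fg}
\E\,\bd_1(m^M_\bY,m)\le CM^{-1/(d+2)}.
\end{equation}

\subsection{Main results}

\begin{assumption}\label{assump}
\begin{enumerate}
\item $H$ and $G$ are smooth.
\item $|H(x,p,m)-H(x',p',m')|\le C(1+|p|+|p'|)\big(|x-x'|+|p-p'|+\bd_1(m,m')\big)$.
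\item $D^2_{pp}H(x,p,m)$ is positive definite at every point.
\end{enumerate}
\end{assumption}

Condition (2) is the standing hypothesis of \cite{DJS}. Throughout, $U$ is the viscosity solution constructed there.

\begin{thm}[Rate with common noise]\label{thm.common}
Let Assumption \ref{assump} hold and $a_0\ge0$. There is a constant $C$, and for each $\eps>0$ a constant $C_\eps$, such that for all $N$, $t$ and $\bx$,
\[
-\frac{C_\eps}{N^{1-\eps}}\le V^N(t,\bx)-U(t,m^N_\bx)\le\frac CN.
\]
\end{thm}

\begin{thm}[Exact rate without common noise]\label{thm.log}
Let Assumption \ref{assump} hold and $a_0=0$. For all $N\ge2$, $t$ and $\bx$,
\[
-\frac{C\log N}{N}\le V^N(t,\bx)-U(t,m^N_\bx)\le\frac CN.
\]
\end{thm}

\begin{thm}[Propagation of chaos]\label{thm.chaos}
In the setting of Theorem \ref{thm.log}, let $\bP$ be the law on path space of the optimal particle system \eqref{flow}, started from any $(t_0,\bx)$. Then $\bP$ is a convex combination $\sum_Sw_S\bQ_S$ of at most $N^C$ probability measures, whose one-particle marginals $\bQ^i_S$ satisfy
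\[
\sum_Sw_S\,\cR\big(\bQ_S\,\big|\,\bQ^1_S\otimes\dots\otimes\bQ^N_S\big)\le C\log N.
\]
\end{thm}

The proof also shows that the averaged marginals of these components are, on average, $O(N^{-1}\log N)$-optimal for the mean field problem; see \eqref{final}.

\begin{thm}[Sharpness]\label{thm.sharp}
For every $d\ge1$ and $a_0\ge0$ there are $T$, a smooth $G$ and points $\bx_N\in(\T^d)^N$ with the following properties.
\begin{enumerate}
\item[(a)] For $H=\frac12|p|^2$, we have $U(0,m^N_{\bx_N})-V^N(0,\bx_N)\ge(\log N-C)/N$.
\item[(b)] For some convex $H=H(p)$ satisfying (1) and (2) of Assumption \ref{assump}, and all large $N$, we have $U(0,m^N_{\bx_N})-V^N(0,\bx_N)\ge cN^{-1/2}$.
\end{enumerate}
\end{thm}

\subsection{Known facts}

We use the following results of \cite{DJS}: Theorems 2.6--2.8 and Lemmas 3.1 and 3.5, in the numbering of the arXiv version.

\begin{prop}\label{prop.djs}
Under (1) and (2) of Assumption \ref{assump}, $U$ is $\bd_1$-Lipschitz in $m$ uniformly in $t$, and $\sup_{t,\bx}|V^N(t,\bx)-U(t,m^N_\bx)|\to0$. Each $V^N$ is smooth and symmetric. There are constants $R$ and $C_k$ such that, for all $N$ and all indices $i,i_1,\dots,i_k$, distinct or not,
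\begin{equation}\label{djs}
|D_{x^i}V^N|\le R/N,\qquad|D_{x^{i_1}}\cdots D_{x^{i_k}}V^N|\le C_k/N.
\end{equation}
\end{prop}

\section{Uniform estimates for \eqref{hjbn}}

Assumption \ref{assump} is in force until the end of Section \ref{sec.log}. Set $W=NV^N$ and $\bH(\bx,\bp)=\sum_iH(x^i,p^i,m^N_\bx)$, so that
\begin{equation}\label{Weq}
\partial_tW+\cL^NW=\bH(\bx,DW).
\end{equation}
On $\{\max_i|p^i|\le R\}$ we have
\begin{equation}\label{Hbounds}
\bH_{pp}\ge2cI,\qquad\|\bH_{pp}\|+\|\bH_{px}\|+\|\bH_{xx}\|+\|D^2W(T,\cdot)\|\le C
\end{equation}
in operator norm. Indeed, each of these matrices is the sum of a block diagonal matrix with bounded blocks and a matrix with entries $O(1/N)$.

Let $\bb(t,\bx)=-\bH_p(\bx,DW(t,\bx))$. Its components $b^i$ are bounded uniformly in $N$. The \emph{optimal flow} is the solution of
\begin{equation}\label{flow}
dX^i_t=b^i(t,\bX_t)\,dt+\sqrt2\,dB^i_t+\sqrt{2a_0}\,dB^0_t,\qquad i=1,\dots,N,
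\end{equation}
where $B^0,\dots,B^N$ are independent Brownian motions with filtration $(\cF_t)$. Its generator is $\cL^N+\bb\cdot D$.

\begin{lem}\label{lem.riccati}
We have $D^2W\le CI$. Moreover, let $0<\tau\le\min(t,1)$ and let $\bX$ be the optimal flow started from any point at time $t-\tau$. For every unit vector $\xi\in\R^{dN}$ and every smooth $f:(\T^d)^N\to\R$,
\begin{equation}\label{two}
\E\ip{\xi,D^2W(t,\bX_t)\xi}\ge-\frac C\tau,\qquad
\big|\E\ip{Df(\bX_t),\xi}\big|\le\frac C{\sqrt\tau}\big(\E f(\bX_t)^2\big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $P_\theta=D^2W(\theta,\bX_\theta)$ and let $h_\theta\in\R^{dN}$ be a deterministic $C^1$ curve. We differentiate \eqref{Weq} twice and apply It\^o's formula, \eqref{Hbounds} and Young's inequality:
\begin{equation}\label{riccati}
\begin{split}
\frac d{d\theta}\E\ip{h,Ph}&=\E\Big[\ip{Ph,\bH_{pp}Ph}+2\ip{Ph,\dot h+\bH_{px}h}+\ip{h,\bH_{xx}h}\Big]\\
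&\ge c\,\E|Ph|^2-C\big(|h|^2+|\dot h|^2\big).
\end{split}
\end{equation}
Taking $h$ constant and integrating from the starting time to $T$ gives $D^2W\le CI$.

Now take $h_\theta=\tau^{-1}(\theta-t+\tau)\xi$ on $[t-\tau,t]$. Then
\[
c\,\E\int_{t-\tau}^t|Ph|^2\,d\theta-\frac C\tau\le\E\ip{\xi,P_t\xi}\le C.
\]
This proves the first inequality in \eqref{two}, and also $\E\int|Ph|^2\le C/\tau$. The process $\zeta=\dot h-D\bb\,h=\dot h+\bH_{px}h+\bH_{pp}Ph$ therefore satisfies $\E\int|\zeta|^2\le C/\tau$.

Let $g$ solve $(\partial_\theta+\cL^N+\bb\cdot D)g=0$ with $g(t,\cdot)=f$. The drift of $\ip{Dg(\theta,\bX_\theta),h_\theta}$ is $\ip{Dg,\zeta}$. The process $g(\theta,\bX_\theta)$ is a martingale whose integrand against $\bB=(B^1,\dots,B^N)$ is $\sqrt2Dg$. Hence
\[
\E\ip{Df(\bX_t),\xi}=\E\int_{t-\tau}^t\ip{Dg,\zeta}\,d\theta=\frac1{\sqrt2}\,\E\Big[f(\bX_t)\int_{t-\tau}^t\zeta\cdot d\bB\Big].
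\]
The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{cor}\label{cor.trace}
Let $\bX$ be as in Lemma \ref{lem.riccati}. For every smooth $\Phi:(\T^d)^N\to\R$, every deterministic orthogonal projection $\Pi$ of $\R^{dN}$ and every $\eta\in(0,1]$,
\[
-\E\tr\big(\Pi D^2\Phi(\bX_t)\big)\le\eta\,\E|D\Phi(\bX_t)-DW(t,\bX_t)|^2+\frac{C\rank\Pi}{\eta\tau},
\]
with $C$ independent of $\Phi$, $\Pi$ and $\eta$.
\end{cor}

\begin{proof}
Applying \eqref{two} to $f=\ip{D\Phi-DW(t,\cdot),\xi}$ gives $-\E\ip{\xi,D^2\Phi\,\xi}\le\eta\E f^2+C/(\eta\tau)$. Sum over an orthonormal basis of the range of $\Pi$.
\end{proof}

We close this section with the upper bound in Theorems \ref{thm.common} and \ref{thm.log}.

\begin{prop}\label{prop.upper}
We have $V^N(t,\bx)\le U(t,m^N_\bx)+C/N$.
\end{prop}

\begin{proof}
Let $M=Nk$ and write points of $(\T^d)^M$ as $\by=(y^{i,j})_{i\le N,\,j\le k}$. Let $J_1,\dots,J_N$ be independent and uniform in $\{1,\dots,k\}$, and set
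\[
Y^i=y^{i,J_i},\qquad\widetilde V(t,\by)=\E V^N(t,\bY),\qquad\mu=m^M_\by,\qquad p^i=ND_{x^i}V^N(t,\bY).
\]
Then $\cL^M\widetilde V=\E\cL^NV^N(t,\bY)$ and $MD_{y^{i,j}}\widetilde V=\E[p^i|J_i=j]$. Write $\E_i=\E[\,\cdot\,|J_i]$ and $\bar p^i=\E_ip^i$. By independence,
\begin{equation}\label{indep}
\|\E_im^N_\bY-\mu\|_{-s}\le C/N,\qquad\E_i\|m^N_\bY-\mu\|^2_{-s}\le C/N.
\end{equation}
Strict convexity gives
\[
H(Y^i,p^i,m^N_\bY)\ge H(Y^i,\bar p^i,m^N_\bY)+D_pH(Y^i,\bar p^i,m^N_\bY)\cdot(p^i-\bar p^i)+c|p^i-\bar p^i|^2.
\]
Replacing $m^N_\bY$ by $\mu$ in the middle term costs at most $c|p^i-\bar p^i|^2+C\|m^N_\bY-\mu\|_{-s}^2$, and the resulting term has zero conditional mean. By \eqref{taylor} and \eqref{indep},
\[
\E_iH(Y^i,p^i,m^N_\bY)\ge H(Y^i,\bar p^i,\mu)-C/N,\qquad\E G(m^N_\bY)\le G(\mu)+C/N.
\]
So $\widetilde V$ is a subsolution of the $M$-particle equation up to errors $C/N$, and the maximum principle gives $\widetilde V\le V^M+C/N$. Take $y^{i,j}=x^i$ and let $k\to\infty$.
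\end{proof}

\section{Predicting smooth functions of the particles}

For $F:\T^d\to\R$ we write $F(\bx)=(F(x^i))_{i\le N}\in\R^N$.

\begin{prop}\label{prop.predict}
Fix $\eps\in(0,1)$ and $\kappa\ge1$. There are integers $r$ and $N_0$ such that the following holds for $N\ge N_0$. Let $\bX$ be the optimal flow started from any $(t_0,\bx)$, let $t\in(t_0,T]$, and set
\[
\sigma=\min(t-t_0,N^{-\eps}),\qquad\tau=\sigma N^{-\eps}.
\]
There is an $\cF_{t-\tau}$-measurable subspace $\cE\subset\R^N$ with $\dim\cE\le N^{(2d+2)\eps}$ such that, with probability at least $1-N^{-\kappa}$,
\begin{equation}\label{predict}
\dist\big(F(\bX_t),\cE\big)\le\tfrac12|F(\bX_t)|+N^{-\kappa}\|F\|_{C^r}\qquad\text{for all }F\in C^r(\T^d).
\end{equation}
\end{prop}

\begin{proof}
The class of functions $F$ and its norm are translation invariant. We may therefore subtract $\sqrt{2a_0}(B^0_\theta-B^0_{t-\sigma})$ from every $X^i_\theta$, $\theta\ge t-\sigma$. Only the boundedness of the drifts is used below. We condition on $\cF_{t-\sigma}$ and take $N$ large.

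\smallskip\noindent\textit{Step 1: Rescaling.}
Let $y^i=X^i_{t-\sigma}$ and $g^i=\sqrt{2/\sigma}\,(B^i_t-B^i_{t-\sigma})$. The $g^i$ are independent with law $\mathcal N(0,2I)$. By Gaussian tail bounds, outside an event of probability at most $N^{-\kappa}/2$ we have, for all $i$ and for $\theta\in\{t-\tau,t\}$,
\begin{equation}\label{good}
X^i_\theta=y^i+\sqrt\sigma\,(g^i+e^i_\theta),\qquad|g^i|\le\log N,\qquad|e^i_\theta|\le CN^{-\eps/2}\log N.
\end{equation}

Let $\mathcal T$ be the space of real trigonometric polynomials of degree at most $\lceil N^\eps\rceil$ in each variable. Its dimension is $n\le CN^{d\eps}$. Fix an integer $k$ with $\eps k/2\ge\kappa+2$. For $f\in\mathcal T$, let $\pi_i^f$ be the Taylor polynomial of degree $k$ at $0$ of $z\mapsto f(y^i+\sqrt\sigma z)$. Define quadratic forms on $\mathcal T$ by\[
q_i(f)=\E\,\pi_i^f(g^i)^2\quad(1\le i\le N),\qquad q_0(f)=N^{-2\kappa-4}\|f\|_{L^2}^2.
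\]
We identify them with matrices in an $L^2$-orthonormal basis. Bernstein's inequality gives $q_i\le N^Cq_0$.

\smallskip\noindent\textit{Step 2: Removing the influential particles.}
Let $\eta=N^{-\eps}/n$. For $J\subset\{1,\dots,N\}$ put $Q_J=q_0+\sum_{i\in J}q_i$. Choose $J$ to minimize
\[
\log\det Q_J+\eta\,|J^c|,
\]
taking the first minimizer in some fixed order, and write $Q=Q_J$. Comparison with the full set gives $\eta|J^c|\le Cn\log N$. For $i\in J$, comparison with $J\setminus\{i\}$ and the concavity of $\log\det$ give
\[
\ell_i:=\tr(Q^{-1}q_i)\le\log\det Q-\log\det(Q-q_i)\le\eta.
\]
Also $\sum_{i\in J}\ell_i\le n$. Define
\[
\cE=\{f(\bX_{t-\tau}):f\in\mathcal T\}+\{v\in\R^N:v^i=0\text{ for all }i\in J\}.
\]
This space is $\cF_{t-\tau}$-measurable, and $\dim\cE\le n+Cn^2N^\eps\log N\le N^{(2d+2)\eps}$.

\smallskip\noindent\textit{Step 3: Concentration.}
In coordinates on $\mathcal T$ for which $Q$ is the identity, $\pi_i^f(g^i)=\ip{f,\gamma_i}$. The vectors $\gamma_i$ are independent, with $\E\gamma_i\gamma_i^\top=q_i$ and $\E|\gamma_i|^2=\ell_i$. Their coordinates are polynomials of degree at most $k$ in $g^i$. All moments are equivalent on this finite-dimensional space of polynomials, so $\||\gamma_i|^2\|_{L^p}\le C_p\ell_i$ for $p\ge2$. The Marcinkiewicz-Zygmund inequality for the Hilbert-Schmidt norm yields
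\[
\Big\|\sum_{i\in J}(\gamma_i\gamma_i^\top-q_i)\Big\|_{L^p}\le C_p\Big(\sum_{i\in J}\ell_i^2\Big)^{1/2}\le C_pN^{-\eps/2}.
\]
Taking $p$ large, this sum has norm at most $1/2$ outside an event of probability $N^{-\kappa}/2$. In that case
\begin{equation}\label{lower}
Q(f)\le2\Big(q_0(f)+\sum_{i\in J}\pi_i^f(g^i)^2\Big)\qquad\text{for all }f\in\mathcal T.
\end{equation}

\smallskip\noindent\textit{Step 4: Conclusion.}
Assume \eqref{good} and \eqref{lower}. Let $\|F\|_{C^r}\le1$ and let $f\in\mathcal T$ be the Fourier truncation of $F$. If $r$ is large enough in terms of $d,\eps,\kappa$, then
\[
|F(\bX_t)-f(\bX_t)|\le N^{-\kappa-1},\qquad\|f\|_{C^{k+1}}\le C,\qquad\|f\|_{L^2}\le1.
\]
Let $a=(\pi_i^f(g^i))_{i\in J}$ and let $|\cdot|_J$ be the Euclidean norm of the coordinates in $J$. The coefficients of $\pi_i^f$ are bounded by $Cq_i(f)^{1/2}$, so \eqref{good} gives
\[
|\pi_i^f(g^i+e^i_\theta)-\pi_i^f(g^i)|\le N^{-\eps/4}q_i(f)^{1/2}.
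\]
The Taylor remainders have total Euclidean norm at most $C\sqrt N(N^{-\eps/2}\log N)^{k+1}\le N^{-\kappa-1}$. Using \eqref{lower}, we find for $\theta\in\{t-\tau,t\}$ that
\[
|f(\bX_\theta)-a|_J\le N^{-\eps/4}Q(f)^{1/2}+N^{-\kappa-1}\le\tfrac15|a|+2N^{-\kappa-1}.
\]
It follows that $|f(\bX_t)-f(\bX_{t-\tau})|_J\le\frac12|f(\bX_t)|+5N^{-\kappa-1}$. The left side bounds $\dist(f(\bX_t),\cE)$, and \eqref{predict} follows.
\end{proof}

\section{Convergence with common noise}

\begin{proof}[Proof of Theorem \ref{thm.common}]
By Proposition \ref{prop.upper}, only the lower bound remains. Fix a small $\eps>0$. Since $V^N$ and $U$ are uniformly bounded, we may take $N$ large.

\smallskip\noindent\textit{Step 1: The test function.}
Let $M=N^{d+2}$ and define
\[
\phi(t,m)=\E V^M(t,\bY),\quad\bY\sim m^{\otimes M},\qquad\Phi(t,\bx)=N\phi(t,m^N_\bx).
\]
By the symmetry of $V^M$,
\begin{align*}
D_m\phi(t,m,x)&=M\,\E D_{x^1}V^M(t,x,Y^2,\dots,Y^M),\\
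D_{mm}\phi(t,m,x,y)&=M(M-1)\,\E D_{x^1x^2}V^M(t,x,y,Y^3,\dots,Y^M).
\end{align*}
Hence $\cL\phi=\E\cL^MV^M(t,\bY)$, and \eqref{djs} implies, for every $r$,
\begin{equation}\label{phibounds}
|D_m\phi|\le R,\qquad|D_xD_m\phi|\le C,\qquad\|D_{mm}\phi(t,m,\cdot,\cdot)\|_{C^r}\le C_rM.
\end{equation}
Average the equation for $V^M$ over $\bY$. Replace $m^M_\bY$ by $m$ using \eqref{fg}, and apply Jensen's inequality conditionally on $Y^1$. We obtain
\begin{equation}\label{sub}
-\partial_t\phi-\cL\phi+\int H(x,D_m\phi,m)\,dm\le\frac CN,\qquad\phi(T,\cdot)\le G+\frac CN.
\end{equation}

Let $A=A(t,\bx)$ be the symmetric $dN\times dN$ matrix with blocks $A_{ij}=\frac1ND_{mm}\phi(t,m^N_\bx,x^i,x^j)$. Then $D^2\Phi-A$ is block diagonal with blocks $D_xD_m\phi(t,m^N_\bx,x^i)$, and $\cL^N\Phi=N\cL\phi+\tr A$. Moreover $\Phi(t,\bx)=N\E V^M(t,x^{I_1},\dots,x^{I_M})$ with independent uniform indices $I_l$. Since $D^2V^M\le(C/M)I$ by Lemma \ref{lem.riccati}, we get $D^2\Phi\le CI$. In summary,
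\begin{equation}\label{Abounds}
\|D^2\Phi-A\|\le C,\qquad A\le CI,\qquad\|A\|+|\tr A|\le CM.
\end{equation}

Set $Z=\Phi-W$. By \eqref{sub}, \eqref{Weq} and \eqref{Hbounds},
\[
-(\partial_t+\cL^N+\bb\cdot D)Z+c|DZ|^2\le C-\tr A,\qquad Z(T,\cdot)\le C.
\]
Along the optimal flow started from $(t_0,\bx)$, It\^o's formula gives
\begin{equation}\label{Z}
Z(t_0,\bx)\le C+\int_{t_0}^T\E\big[-\tr A-c|DZ|^2\big](t,\bX_t)\,dt.
\end{equation}

\smallskip\noindent\textit{Step 2: The trace.}
Fix $t>t_0$ and take $r$, $\tau$ and $\cE$ from Proposition \ref{prop.predict} with $\kappa=d+4$. Let $\Pi$ be the orthogonal projection of $\R^{dN}$ onto the vectors whose $d$ components all belong to $\cE$. Write $A=A(t,\bX_t)=A_+-A_-$ for the decomposition into positive and negative parts.

Let $v$ be a unit eigenvector of $A$ with eigenvalue $\lambda\le-1/N$. Then $v^i=F(X^i_t)$ for the vector field
\[
F(x)=\frac1{N\lambda}\sum_jD_{mm}\phi(t,m^N_{\bX_t},x,X^j_t)\,v^j,
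\]
and $\|F\|_{C^r}\le CMN=CN^{d+3}$ by \eqref{phibounds}. On the event \eqref{predict}, applied to each component of $F$, we get $|v-\Pi v|\le\frac12+C/N$. Hence $|\Pi v|^2\ge\frac12$. The eigenvalues in $(-1/N,0)$ contribute at most $d$ to $\tr A_-$. On this event, therefore,
\[
-\tr A\le\tr A_-\le d+2\tr(\Pi A_-)=d+2\tr(\Pi A_+)-2\tr(\Pi A)\le d+C\rank\Pi-2\tr(\Pi D^2\Phi),
\]
where we used \eqref{Abounds}. On the complement, which has probability at most $N^{-d-4}$, all these terms are $O(N^{d+3})$.

Since $\Pi$ is $\cF_{t-\tau}$-measurable, the Markov property lets us apply Corollary \ref{cor.trace} conditionally on $\cF_{t-\tau}$. With $\eta=\min(c/2,1)$ we obtain
\[
\E\big[-\tr A-c|DZ|^2\big](t,\bX_t)\le\frac{CN^{(2d+2)\eps}}{\tau}\le CN^{(2d+4)\eps}\Big(1+\frac1{t-t_0}\Big).
\]
We use this in \eqref{Z} for $t-t_0\ge1/M$, and the bound $|\tr A|\le CM$ for smaller times. This gives $Z\le CN^{(2d+4)\eps}\log N$. After renaming $\eps$,
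\begin{equation}\label{phiV}
\phi(t,m^N_\bx)\le V^N(t,\bx)+CN^{-1+\eps}.
\end{equation}

\smallskip\noindent\textit{Step 3: Iteration.}
Let $e_N=\sup_{t,\bx}\big(U(t,m^N_\bx)-V^N(t,\bx)\big)_+$. By \eqref{fg} and the Lipschitz continuity of $U$,
\[
U(t,m)\le\E U(t,m^M_\bY)+C/N\le\phi(t,m)+e_M+C/N.
\]
With \eqref{phiV}, this gives $e_N\le e_{N^{d+2}}+CN^{-1+\eps}$. Iterating, and using $e_N\to0$ from Proposition \ref{prop.djs},
\[
e_N\le C\sum_{j\ge0}N^{-(1-\eps)(d+2)^j}\le CN^{-1+\eps}.\qedhere
\]
\end{proof}

\section{The case of no common noise}\label{sec.log}

In this section $a_0=0$. We first record a concentration estimate.

\begin{lem}\label{lem.conc}
Let $\bQ$ be a probability measure on a product of $N$ spaces, with marginals $\bQ^i$. Let $Y_i$ be a centered function of the $i$-th coordinate, with values in the unit ball of a separable Hilbert space. Suppose that $\frac1N\sum_i\E\|Y_i\|^2\le v$, where $v\in(0,1]$. Then
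\[
\E^\bQ\Big\|\frac1N\sum_iY_i\Big\|^2\le\frac{2\big(\cR(\bQ|\otimes_i\bQ^i)+\log3\big)}{N\Lambda(v)},\qquad\Lambda(v)=(1+v)\log(1+1/v)-1.
\]
In particular, $\Lambda(v)\to\infty$ as $v\to0$.
\end{lem}

\begin{proof}
Let $\bar Y=\frac1N\sum_iY_i$ and $h(u)=(1+u)\log(1+u)-u$. Under the product measure, Bennett's inequality in Hilbert space \cite[Theorem 3.4]{Pin} states that $\|\bar Y\|\ge\rho$ has probability at most $2e^{-Nvh(\rho/v)}$. As $h(u)/u^2$ is decreasing, this is at most $2e^{-N\Lambda(v)\rho^2}$ for $\rho\le1$. Since $\|\bar Y\|\le1$, the expectation of $\exp(\frac12N\Lambda(v)\|\bar Y\|^2)$ under the product measure is at most $3$. The entropy inequality gives the claim.
\end{proof}

By \eqref{djs}, modifying $H$ for $|p|>R$ changes none of the functions $V^N$. We replace $H$ by $\chi(p)H+\Gamma\psi(p)$. Here $\chi$ is a smooth cutoff equal to $1$ on $B_{R+1}$, and $\psi$ is smooth and convex, vanishes on $B_R$, and has Hessian $2I$ outside $B_{R+1}$. For $\Gamma$ large, $cI\le D^2_{pp}H\le CI$ everywhere. The Lagrangian
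\[
L(x,a,m)=\sup_p\{-a\cdot p-H(x,p,m)\}
\]
then satisfies $cI\le D^2_{aa}L\le CI$ and $c|a|^2-C\le L\le C(1+|a|^2)$. By the envelope theorem, $\frac{\delta L}{\delta m}(x,a,m,\cdot)$ is bounded in $H^s$ and Lipschitz in $(a,m)\in\R^d\times H^{-s}$.

Suppose that $dX^i=\alpha^i\,dt+\sqrt2\,dB^i$ and $\bX_{t_0}=\bx$ on some filtered probability space, with square-integrable drifts. It\^o's formula gives
\begin{equation}\label{verif}
V^N(t_0,\bx)\le\E\Big[\int_{t_0}^T\frac1N\sum_iL(X^i_t,\alpha^i_t,m^N_{\bX_t})\,dt+G(m^N_{\bX_T})\Big],
\end{equation}
with equality for the optimal flow.

We also use Girsanov's theorem in its finite entropy form \cite{Leo}. Let the reference measure be the law of $\bx+\sqrt2\,\bB$, or of this process with a bounded drift. Under any $\bQ$ of finite relative entropy, the canonical process acquires an additional drift $\gamma$, adapted to the canonical filtration, and the relative entropy equals $\frac14\E^\bQ\int|\gamma|^2\,dt$.

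\begin{proof}[Proof of Theorems \ref{thm.log} and \ref{thm.chaos}]
Let $\bP$ be the law of the optimal flow from $(t_0,\bx)$, lifted to $\R^{dN}$. We abbreviate $V=V^N(t_0,\bx)$ and $m_t=m^N_{\bX_t}$.

\smallskip\noindent\textit{Step 1: Conditioning.}
Regard a curve of measures $\nu$ as the element $\iota(\nu)=((\nu_t)_t,\nu_T)$ of the Hilbert space $\mathcal H=L^2([t_0,T];H^{-s})\times H^{-s}$. Let $K$ be an integer, to be chosen independently of $N$. Let $\Pi$ be the orthogonal projection of $\mathcal H$ which keeps the Fourier modes of length at most $K$, and averages the first component over $K$ equal time intervals.

The variable $\Pi\iota(m)$ takes values in a bounded subset of a finite-dimensional space. Partition this subset into at most $N^{C_K}$ cells of diameter at most $N^{-1/2}$. Let $S$ range over the corresponding events of positive probability, and set $w_S=\bP(S)$ and $\bQ_S=\bP(\cdot|S)$.

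Under $\bQ_S$ the drift of $\bX$ is $\alpha=\bb+\gamma_S$, with $\frac14\E^{\bQ_S}\int|\gamma_S|^2=\log(1/w_S)$. Let $J_S$ be the right side of \eqref{verif} under $\bQ_S$, and put $\delta_S=J_S-V\ge0$. For every bounded adapted process $\vartheta$,
\[
\sum_Sw_S\,\E^{\bQ_S}\int\vartheta\cdot\gamma_S\,dt=\E^\bP\int\vartheta\cdot(d\bX-\bb\,dt)=0.
\]
Expand $L$ to second order around $a=b^i$, and use this identity with $\vartheta^i=D_aL(X^i,b^i,m_t)$. We get
\begin{equation}\label{pin}
\sum_Sw_S\delta_S\le\frac CN\sum_Sw_S\log\frac1{w_S}\le\frac{C_K\log N}N.
\end{equation}

\smallskip\noindent\textit{Step 2: Making the particles independent.}
Fix $S$, and let $\E$ denote expectation under $\bQ_S$. The constants $c,C$ in Steps 2 and 3 do not depend on $K$. Define
\[
\bar\alpha^i_t=\E\big[\alpha^i_t\,\big|\,X^i_\theta,\ \theta\le t\big],\qquad\mu_t=\E m_t,\qquad\cD_S=\frac1N\sum_i\E\int_{t_0}^T|\alpha^i_t-\bar\alpha^i_t|^2\,dt.
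\]
In its own filtration, $X^i$ has drift $\bar\alpha^i$. Subtracting the entropies of the marginals from that of $\bQ_S$, all relative to Wiener measure, gives
\begin{equation}\label{entropy}
\cR\big(\bQ_S\,\big|\otimes_i\bQ^i_S\big)=\frac14\sum_i\E\int\big(|\alpha^i|^2-|\bar\alpha^i|^2\big)\,dt=\frac N4\cD_S.
\end{equation}
Apply \eqref{verif} to $Nk$ independent particles, $k$ of which have law $\bQ^i_S$ for each $i$, and let $k\to\infty$. The law of large numbers and Proposition \ref{prop.djs} give
\begin{equation}\label{UJ}
U(t_0,m^N_\bx)\le\bar J_S:=\frac1N\sum_i\E\int_{t_0}^TL(X^i_t,\bar\alpha^i_t,\mu_t)\,dt+G(\mu_T).
\end{equation}

We now compare $\bar J_S$ with $J_S$. Let $e_t=m_t-\mu_t$ and $f^i_t=\frac{\delta L}{\delta m}(X^i_t,\bar\alpha^i_t,\mu_t,\cdot)\in H^s$. Then
\begin{align*}
L(X^i_t,\alpha^i_t,m_t)&\ge L(X^i_t,\alpha^i_t,\mu_t)+\ip{f^i_t,e_t}-C|\alpha^i_t-\bar\alpha^i_t|\,\|e_t\|_{-s}-C\|e_t\|^2_{-s},\\
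\E L(X^i_t,\alpha^i_t,\mu_t)&\ge\E L(X^i_t,\bar\alpha^i_t,\mu_t)+c\,\E|\alpha^i_t-\bar\alpha^i_t|^2.
\end{align*}
Since $\E e_t=0$, we may replace $f^i_t$ by $f^i_t-\E f^i_t$ when taking expectations. These are bounded functions of the $i$-th path. Lemma \ref{lem.conc} with $v=1$ and \eqref{entropy} give
\[
\E\Big\|\frac1N\sum_i(f^i_t-\E f^i_t)\Big\|_{H^s}^2\le C(\cD_S+1/N).
\]
Also $\E G(m_T)\ge G(\mu_T)-C\E\|e_T\|^2_{-s}$. By Young's inequality,
\begin{equation}\label{gain}
J_S\ge\bar J_S+c\,\cD_S-C\,\E\|\iota(e)\|_{\mathcal H}^2-C/N.
\end{equation}

\smallskip\noindent\textit{Step 3: The fluctuations.}
Suppose that $\delta_S\le1$. The coercivity of $L$ gives $\frac1N\sum_i\E\int|\alpha^i|^2\le C$. By the choice of the cells, $\|\Pi\iota(e)\|_{\mathcal H}\le N^{-1/2}$ almost surely under $\bQ_S$.

For the other modes, write $(I-\Pi)\iota(e)=\frac1N\sum_i(Y_i-\E Y_i)$, with $Y_i=(I-\Pi)\iota(\delta_{X^i})$. Let $[t]$ be the left endpoint of the time interval containing $t$. Then $\|Y_i\|_{\mathcal H}\le C$, and
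\[
\frac1N\sum_i\E\|Y_i\|^2_{\mathcal H}\le CK^{d-2s}+\frac CN\sum_i\E\int_{t_0}^T|X^i_t-X^i_{[t]}|^2\,dt\le\frac CK.
\]
Lemma \ref{lem.conc} and \eqref{entropy} therefore yield
\[
\E\|\iota(e)\|^2_{\mathcal H}\le\frac1N+\frac C{\Lambda(C/K)}\Big(\cD_S+\frac1N\Big).
\]
We now fix $K$ so large that \eqref{gain} becomes
\begin{equation}\label{gain2}
\bar J_S+\frac c2\cD_S\le V+\delta_S+\frac CN\qquad\text{whenever }\delta_S\le1.
\end{equation}

\smallskip\noindent\textit{Step 4: Conclusion.}
For large $N$, \eqref{pin} provides an event $S$ with $\delta_S\le CN^{-1}\log N\le1$. Then \eqref{UJ} and \eqref{gain2} give $U(t_0,m^N_\bx)\le V+CN^{-1}\log N$. Together with Proposition \ref{prop.upper}, this proves Theorem \ref{thm.log}.

Next, \eqref{gain2} and Proposition \ref{prop.upper} give
\[
\bar J_S-U(t_0,m^N_\bx)+\cD_S\le C(\delta_S+1/N)
\]
when $\delta_S\le1$. The same bound holds when $\delta_S>1$, because the left side is always at most $C+\frac CN\sum_i\E\int|\alpha^i|^2\le C(1+\delta_S)$. Averaging and using \eqref{pin},
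\begin{equation}\label{final}
\sum_Sw_S\Big[\big(\bar J_S-U(t_0,m^N_\bx)\big)+\cD_S\Big]\le\frac{C\log N}N.
\end{equation}
Both terms in the bracket are non-negative, so \eqref{entropy} gives Theorem \ref{thm.chaos}.
\end{proof}

\section{Examples}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
The solutions below depend only on the first coordinate of each particle, so we take $d=1$. Let
\[
G(m)=-\beta|\widehat m|^2,\qquad\widehat m=\int e^{2\pi\mathrm ix}\,m(dx),\qquad x^j_N=j/N.
\]
In (a), $H(p)=p^2/2$. In (b), $H$ is smooth, even and convex, vanishes on $[-1,1]$, and has constant positive second derivative for large $|p|$. The data are translation invariant. Hence the solution of \eqref{hjbn} with $a_0=0$ is invariant under simultaneous translations, and solves \eqref{hjbn} for every $a_0$. We may therefore take $a_0=0$.

For $z\in\mathbb C$, let $v_z$ solve
\[
-\partial_tv_z-v_z''+H(v_z')=0,\qquad v_z(T,x)=-2\beta\operatorname{Re}(\bar ze^{2\pi\mathrm ix}),
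\]
and set $\Psi(t,z,m)=\beta|z|^2+\int v_z(t,\cdot)\,dm$. Then $G(m)=\min_z\Psi(T,z,m)$, with the minimum at $z=\widehat m$.

The function $U$ is the value of the associated mean field control problem, by \cite[Proposition 6.3]{DJS}; the gradient bounds allow us to restrict the controls to a compact set. Exchanging the infimum over controls with the minimum over $z$, we find
\[
U(t,m)=\min_{z\in\mathbb C}\Psi(t,z,m),
\]
and the minimum is attained in the unit disc. Each $\Psi(t,z,m^N_\bx)$ solves the differential equation in \eqref{hjbn}, so $V^N(t,\bx)\le\Psi(t,z,m^N_\bx)$.

Let $\lambda$ be Lebesgue measure and $T\ge1$. Consider a control which vanishes before $T-1$ and then steers $\lambda$ smoothly to the density $1+\frac12\cos2\pi x$. Its running cost does not depend on $\beta$ or $T$. We may thus fix $\beta$, independently of $T$, so that $U(0,\lambda)<0$. The function $\Psi(0,\cdot,\lambda)$ is smooth and radial, and vanishes at $0$. It therefore attains its minimum on a circle $|z|=\rho\in(0,1]$. Since $\bd_1(m^N_{\bx_N},\lambda)\le1/N$, replacing $\lambda$ by $m^N_{\bx_N}$ changes $U$, and $\Psi$ for bounded $z$, by $O(1/N)$. Below, $X^j_t=x^j_N+\sqrt2B^j_t$.

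\smallskip\noindent\textit{Proof of (a).}
The Cole-Hopf transform and a Gaussian integral give
\[
e^{-NV^N(0,\bx_N)/2}=\E\,e^{-NG(m^N_{\bX_T})/2}=\frac{N\beta}{2\pi}\int_{\mathbb C}e^{-N\Psi(0,z,m^N_{\bx_N})/2}\,dz.
\]
The annulus $\big||z|-\rho\big|\le N^{-1/2}$ has area at least $cN^{-1/2}$. On it, $\Psi(0,z,m^N_{\bx_N})\le U(0,m^N_{\bx_N})+C/N$. So the right side is at least $c\sqrt N\exp\big(-NU(0,m^N_{\bx_N})/2\big)$, which proves (a).

\smallskip\noindent\textit{Proof of (b).}
For $|z|\le1$, the function $v_z'$ has mean zero, is bounded by $4\pi\beta$, and solves a viscous conservation law backward in time. Its $L^2$ norm decays exponentially in $T-t$. By parabolic regularity, its supremum also tends to zero, uniformly in $z$. Fix $T$ so large that $|v_z'|\le1$ for $t\in[0,1]$. Then $v_{\pm\rho}$ solve the backward heat equation on $[0,1]$.

The function $v_\rho'$ is odd, and it is positive on $(0,1/2)$ by the strong maximum principle. Hence $f=v_\rho(1,\cdot)-v_{-\rho}(1,\cdot)=v_\rho(1,\cdot)-v_\rho(1,\cdot+\frac12)$ is not constant. Since $H\ge0$,
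\begin{align*}
V^N(0,\bx_N)&\le\E V^N(1,\bX_1)\le\E\min_\pm\Psi(1,\pm\rho,m^N_{\bX_1})\\
&=\frac12\sum_\pm\Psi(0,\pm\rho,m^N_{\bx_N})-\frac12\,\E\Big|\frac1N\sum_jf(X^j_1)\Big|.
\end{align*}
The first term is $U(0,m^N_{\bx_N})+O(1/N)$. The variables $f(X^j_1)$ are independent and bounded, with variances bounded below. The last expectation is therefore at least $cN^{-1/2}$, which proves (b).
\end{proof}

\end{document}
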